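\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator\Pol{Pol}
\DeclareMathOperator\QCSP{QCSP}
\DeclareMathOperator\pr{pr}
\DeclareMathOperator\val{val}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\G}{\mathcal G}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{The Quantified Constraint Satisfaction Problem on Three Elements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the quantified constraint satisfaction problem over any finite constraint language on three elements is in P, NP-complete, coNP-complete, or PSpace-complete. This was known only for languages containing all constants. The proof starts from a criterion for exponentially generated powers that holds for all finite algebras, idempotent or not.
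\end{abstract}

\section{Main Results}

A \emph{constraint language} is a finite set $\Gamma$ of relations on a finite set $A$. The problem $\QCSP(\Gamma)$ asks whether a given sentence $\forall x_1\exists y_1\dots\forall x_n\exists y_n\,\Phi$ holds, where $\Phi$ is a conjunction of atomic formulas (\emph{constraints}) over $\Gamma$.

\begin{thm}\label{main}
Suppose $\Gamma$ is a constraint language on a three-element set. Then $\QCSP(\Gamma)$ is in P, NP-complete, coNP-complete, or PSpace-complete.
\end{thm}

The classification on two elements goes back to Schaefer \cite{Sch}. On three elements, after partial results of Chen \cite{Chen}, Zhuk and Martin \cite{ZM} proved Theorem~\ref{main} for languages containing all relations $x=a$. No way of reducing the general case to this one is known, and \cite{Z24} describes the general three-element case as wide open. Our proof does not use the classification of \cite{ZM}. On four elements there is already a DP-complete example \cite{ZM}.

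A finite algebra $\mathbb A$ has the \emph{PGP property} if the least size of a generating set of $\mathbb A^n$ is bounded by a polynomial in $n$, and the \emph{EGP property} if this size grows exponentially. Zhuk \cite{Z15} showed that one of the two always holds. Let $\Pol(\Gamma)$ be the algebra of \emph{polymorphisms} of $\Gamma$, that is, of operations preserving all its relations. If $\Pol(\Gamma)$ has the PGP property, then $\QCSP(\Gamma)$ is in P or NP-complete \cite{Z21}; this relies on the CSP dichotomy \cite{Bul,Z20}. So we have to study the EGP case. For idempotent algebras it was described in terms of operations in \cite{Z15}. We need a description for all algebras.

\begin{thm}\label{criterion}
Suppose $\mathbb A$ is a finite algebra. Then $\mathbb A$ has the EGP property if and only if there are distinct $a,b\in A$ such that every surjective term operation $f$ has a coordinate $j$ for which $f(u)=a$ and $f(v)=b$ imply $u_j\ne v_j$.
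\end{thm}

Now let $A=\{0,1,\bot\}$. We order $A$ by $\bot\sqsubseteq0$ and $\bot\sqsubseteq1$, order tuples coordinatewise, and denote the meet by $\sqcap$. To \emph{erase} an entry is to replace it by $\bot$. A tuple without $\bot$ is \emph{Boolean}, and $Z(u)$ is the set of positions of zeros in $u$. Put $\bar0=1$, $\bar1=0$, $\bar\bot=\bot$. We call $\Gamma$ \emph{flat} if for every surjective polymorphism $f$ there is $j$ such that either $f(x)\sqsubseteq x_j$ for all $x$, or $f(x)\sqsubseteq\bar x_j$ for all $x$. Theorem~\ref{criterion} will reduce Theorem~\ref{main} to flat languages.

A relation is \emph{definable} if it can be defined from $\Gamma$ and equality using $\wedge$, $\exists$, and $\forall$. Let the variables of a definable relation $R(x,y)$ be split into a tuple $x$ of \emph{inputs} and a tuple $y$ of \emph{outputs}. We call $R$ \emph{total} if all \emph{fibers} $R(u)=\{y\mid (u,y)\in R\}$ are nonempty. Our first condition is the following.
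\begin{itemize}
\item[(L)] Every fiber of every total relation has a least element.
\end{itemize}

Suppose (L) holds. The \emph{least function} $g_R$ of a total relation $R$ sends $u$ to the least element of $R(u)$. A \emph{section} of $R$ is any function $g$ with $g(u)\in R(u)$ for all $u$. Let $\G$ be the set of least functions of total relations with one output. A \emph{polynomial} is obtained from a function in $\G$ by substituting constants for some variables. For $d\in\{0,1\}$, a \emph{$d$-minterm} of $g$ is a minimal tuple $m$ with $g(m)=d$. A \emph{test for $a\in\{0,1\}$} is a unary polynomial $p$ with $p(a)\neq\bot$ and $p(\bar a)=\bot$; its \emph{value} is $p(a)$. Consider three more conditions.
\begin{itemize}
\item[(S)] If $\Psi$ is definable and $\forall v_1\dots\forall v_k\,\Psi(x,v_1,\dots,v_k,y)$ is total, then the latter relation has the same least function as $\forall v\,\Psi(x,v,\dots,v,y)$.
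\item[(T$_0$)] There is no test for $0$, and for all $g\in\G$ and all Boolean $u,v$
\begin{equation}\label{join}
g(u)=g(v)=0\Rightarrow g(u\vee v)=0,\qquad g(u)=1\Rightarrow g(u\vee v)=1.
\end{equation}
\item[(U$_0$)] No $1$-minterm of a function in $\G$ contains $0$. Moreover, if $g\in\G$ is a section of a total relation $R$, $g(u)=0$, and $m$ is a $0$-minterm of $g_R$, then $Z(m)\subseteq Z(u)$.
\end{itemize}
Conditions (T$_1$) and (U$_1$) are obtained by exchanging the roles of $0$ and $1$.

\begin{thm}\label{flat}
Suppose $\Gamma$ is a flat constraint language. Then $\QCSP(\Gamma)$ is
\begin{enumerate}
\item PSpace-complete if \textup{(L)} fails, or \textup{(L)} holds and \textup{(S)} fails;
\item in P if \textup{(L)}, \textup{(S)}, and one of \textup{(T$_0$)}, \textup{(T$_1$)}, \textup{(U$_0$)}, \textup{(U$_1$)} hold;
\item coNP-complete otherwise.
\end{enumerate}
\end{thm}

Some of these tractable cases cannot be explained by adding constants.

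\begin{thm}\label{example}
There is a flat language $\Gamma$ such that $\QCSP(\Gamma)$ is in P, but becomes coNP-complete when the relations $x=a$, $a\in A$, are added to $\Gamma$.
\end{thm}

We borrow three ideas from \cite{ZM}: the existential player should play $\bot$ whenever she can, her moves can be computed against constant continuations, and a short list of plays to check can be computed from the instance. Leading universal variables replace constants, as in \cite{Z21,Z24}. We also use two results of \cite{BBCJK} throughout. A relation is definable if and only if all surjective polymorphisms preserve it. If $\Delta$ is a finite set of definable relations, then $\QCSP(\Delta)$ reduces to $\QCSP(\Gamma)$ in polynomial time.

\section{Proof of Theorem 2 and Reduction to Flat Languages}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Put $k=|A|$. Suppose $a$ and $b$ exist, $n>k$, and $G$ generates $\mathbb A^n$. Take $w\in\{a,b\}^{n-k}$ and append a list of all elements of $A$ to it. A term operation producing this tuple from $G$ is surjective. Hence $w$ is obtained from the first $n-k$ entries of a tuple in $G$ by applying a map $A\to\{a,b\}$. Thus $2^{n-k}\le2^k|G|$.

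Suppose there are no such elements. Then for all $a\ne b$ there is a surjective term operation $f_{ab}$ that has, for each coordinate $j$, tuples $u^j\in f_{ab}^{-1}(a)$ and $v^j\in f_{ab}^{-1}(b)$ agreeing at $j$. Let $s\ge1$ bound the arities of these operations, and put $m=k^2s$. Let $D$ be the set of all $t\in A^{2m}$ such that $t_{2i-1}=t_{2i}$ for some $i$. By \cite[Theorem 3]{Z15}, if $D$ generates $\mathbb A^{2m}$ for some $m\ge k$, then $\mathbb A$ does not have the EGP property.

Take $t\notin D$. Some pair $(a,b)$ occurs at least $s$ times among the pairs $(t_{2i-1},t_{2i})$. Form a matrix whose rows are preimages of the entries of $t$ under $f_{ab}$, using $u^j,v^j$ for the $j$-th occurrence of $(a,b)$. All columns belong to $D$, and $f_{ab}$ maps them to $t$.
\end{proof}

\begin{lem}\label{toflat}
Suppose $|A|=3$ and $\Pol(\Gamma)$ has the EGP property. Then $\QCSP(\Gamma)$ is PSpace-hard, or $\Gamma$ is flat after renaming the elements.
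\end{lem}

\begin{proof}
Call nonempty sets $P,Q\subseteq A$ \emph{separated} if for every surjective polymorphism $f$ there is $j$ such that $P_j=\pr_jf^{-1}(P)$ and $Q_j=\pr_jf^{-1}(Q)$ are disjoint. Separated sets are disjoint, and they exist by Theorem~\ref{criterion}. We can even choose $j$ so that $P_j,Q_j$ are separated. Indeed, if for each $j$ a surjective polymorphism $f_j$ shows that $P_j,Q_j$ are not separated, then $f(f_1,\dots,f_n)$, with the $f_j$ on disjoint sets of variables, shows the same for $P,Q$.

Let $X$ be the set of all $a$ such that $\{a\}$ and $A\setminus\{a\}$ are separated. For $a\in X$ and a surjective polymorphism $f$, the condition $f(x)=a$ is equivalent to $x_j=a'$ or to $x_j\ne a'$, for some $j$ and some $a'\in X$.

Suppose $X=\{a\}$. Then the relation ``one or two of $x,y,w$ equal $a$'' is definable, which gives quantified not-all-equal satisfiability. Suppose $X$ contains distinct $a,b$. The conditions $f(x)=a$ and $f(x)=b$ exclude each other, so they depend on the same variable, and $f$ is a permutation of this variable. Then $\ne$ is definable, which gives quantified 3-coloring. Both problems are PSpace-hard \cite{Sch,BBCJK}.

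Suppose $X=\varnothing$, so that all separated sets are singletons. Assume that $A=\{a,b,c\}$ and $\{a\}$ is separated from both $\{b\}$ and $\{c\}$. For a surjective polymorphism $f$, the first pair gives $j$ such that some value of $x_j$ implies $f(x)=c$. The second gives $j'$ such that some value of $x_{j'}$ implies $f(x)=b$. Hence $j=j'$. Then $f(x)$ determines $x_j$, so $f$ is a permutation of $x_j$. This contradicts $X=\varnothing$. Thus there is exactly one separated pair. If we name it $\{0\},\{1\}$, then $\Gamma$ is flat.
\end{proof}

\section{Least Solutions}

From now on $\Gamma$ is flat. We view a sentence as a game between the universal player and the existential player. In place of constants we use a pair of variables $z=(z_0,z_1)$ with the intended value $z^*=(0,1)$. For $u\in A^n$, the tuple $u[z]$ is obtained from $u$ by replacing $0$ and $1$ by $z_0$ and $z_1$.

For a Boolean tuple $c$, let $N_c$ consist of all tuples other than $(0,1,c)$ and $(1,0,\bar c)$. If a surjective polymorphism returns a Boolean tuple $t$, then $t$ or $\bar t$ is among its arguments. Hence $N_c$ is definable.

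\begin{lem}\label{forbid}
Suppose $\Delta$ is a finite set of definable relations and $k$ is an integer. Then the following problem reduces to $\QCSP(\Gamma)$ in polynomial time. We are given a true sentence $\forall z\,\Theta$ over $\Delta$ and a list of forbidden patterns $w=c$, where $w$ is a tuple of at most $k$ variables and $c$ is Boolean. Decide whether for $z=z^*$ the existential player can win $\Theta$ and avoid all the patterns.
\end{lem}

\begin{proof}
Suppose every surjective polymorphism satisfies $f(x)\sqsubseteq x_j$ for some $j$. Then the constraints $(z,w)\ne(0,1,c)$ are definable, and we add them to $\Theta$.

Otherwise there is a surjective polymorphism with $f(x)\sqsubseteq\bar x_1$, and we add the constraints $N_c(z,w)$. It suffices to turn a winning strategy for $z=(0,1)$ in the new game into one for $z=(1,0)$. The existential player runs one auxiliary play for each argument of $f$. She lifts every universal move to a preimage under $f$, and answers with $f$ applied to the auxiliary answers. The first auxiliary play has $z=(0,1)$, and there she uses the given strategy. In the others she uses a winning strategy for $\forall z\,\Theta$. All constraints of $\Theta$ hold, and $w=\bar c$ would imply $w=c$ in the first play.
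\end{proof}

\begin{lem}\label{least}
If \textup{(L)} fails, then $\QCSP(\Gamma)$ is PSpace-hard. If \textup{(L)} holds, then all least functions are monotone with respect to $\sqsubseteq$.
\end{lem}

\begin{proof}
Take a total relation $R$ and an input tuple $u$. Substitute $z_0,z_1$ at the positions where $u$ has $0,1$, and make the other inputs into additional outputs $v$. The new relation is total. Suppose its fiber at $z^*$ has a least element $(v,y)$. Since $R(u)\ne\varnothing$, all entries of $v$ are $\bot$. So $y$ belongs to $R(u)$ and lies below all elements of $R(u')$ for all $u'\sqsupseteq u$. This proves the second claim. It also shows that if (L) fails, then there is a total relation $R(z,y)$ whose fiber $R(z^*)$ has minimal elements $m_0,\dots,m_k$ with $k\ge1$.

We reduce from quantified 3-CNF. Put $\forall z$ in front and keep the universal variables. Replace each existential variable $p$ by an existential tuple $y^p$ with the constraint $R(z,y^p)$. This sentence is true. Say that $y^p$ \emph{shows} $0$ if $y^p\sqsupseteq m_0$, and shows $1$ if $y^p\sqsupseteq m_i$ for some $i\ge1$. A universal variable shows its value unless the value is $\bot$. For every clause, forbid the patterns in which its three variables show the falsifying values. Each tuple in $R(z^*)$ shows at least one value, and the existential player can show exactly one value of her choice. She may treat a universal move $\bot$ as $0$. Hence she can avoid the patterns if and only if the Boolean sentence is true. It remains to apply Lemma~\ref{forbid}.
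\end{proof}

In all remaining lemmas we assume (L). For a total relation $R(t,y)$ and $h=g_{R'}\in\G$ we write $R(h(x),y)$ for $\exists t\,(R'(x,t)\wedge R(t,y))$, and similarly for several inputs. This relation is total, and its fiber at $u$ contains $R(h(u))$. By monotonicity, its least function is $g_R(h(x))$. Thus $\G$ is closed under composition. It contains the projections and the constant $\bot$, so every polynomial has the form $g(z^*,x)$ with $g\in\G$.

\begin{lem}\label{compute}
There is a polynomial-time algorithm that, given a conjunction of constraints $\Phi(x,y)$ and a tuple $u$, either correctly reports that $\forall x\exists y\,\Phi$ is false, or finds a least solution of $\Phi$ with $x=u$.
\end{lem}

\begin{proof}
We run arc consistency with a parameter $\zeta=(\zeta_0,\zeta_1,\zeta_\bot)\in A^3$. For each variable $w$ we keep a definable relation $D_w(\zeta,w)$. Initially $D_{x_i}$ is $x_i=\zeta_{u_i}$ and the other relations are full. For a constraint $C$ with the set of variables $S$, put $C'=C\wedge\bigwedge_{w\in S}D_w$. We replace $D_w$, $w\in S$, by the projection of $C'$ onto $(\zeta,w)$, and repeat this for all constraints until nothing changes. No solution with $x_i=\zeta_{u_i}$ for all $i$ is ever lost. So if some fiber $D_w(\zeta)$ becomes empty, the sentence is false.

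Otherwise every $C'$ is total with the inputs $\zeta$. The least tuple of its fiber at $(0,1,\bot)$ consists of the least elements of the sets $D_w(0,1,\bot)$. Hence these elements form the required solution.
\end{proof}

\begin{lem}\label{boolean}
Suppose a definable relation $R\subseteq A^n$ contains all Boolean tuples and $(\bot,\dots,\bot)$. Then $R=A^n$.
\end{lem}

\begin{proof}
Any binary relation obtained from $R$ by identifying variables is reflexive, hence total. Its fibers at $0$ and $1$ contain both $0$ and $1$, so by (L) they contain $\bot$. Thus $R$ contains all tuples with at most two different entries. For any other $u$, substitute $z_0,z_1,y$ at the positions of $0,1,\bot$. The resulting relation with the output $y$ is total, as we can take $y=z_0$. Its fiber at $z^*$ contains $0$ and $1$, and hence $\bot$.
\end{proof}

\begin{lem}\label{closure}
Suppose $\forall x\exists y\,\Phi$ holds, and $s(u)$ is the least solution of $\Phi$ with $x=u$. Let $C$ be a constraint of $\Phi$ with the set of variables $S$, and let $J\subseteq S$. Then among the assignments to $S$ that satisfy $C$ and are $\sqsupseteq s(u)$ on $J$ there is a least one, $c(u)$. It agrees with $s(u)$ on $J$. For $w\in S\setminus J$ the function $c_w$ is the least function of a total relation that has $s_w\in\G$ as a section.
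\end{lem}

\begin{proof}
Add to $\Phi$ a copy of $C$ in which the variables of $S\setminus J$ are replaced by new ones. The result is total with the inputs $x$, because the new variables can copy $s(u)$. The least element of its fiber at $u$ consists of $s(u)$ and the least assignment $c^J(u)$ that satisfies $C$ and equals $s(u)$ on $J$. Projecting onto the copy of $w$ gives the last claim for $c^J$.

Fix $u$ and put $J'=\{w\in J\mid s_w(u)\ne\bot\}$. Then $c^{J'}(u)$ is the required assignment $c(u)$. It lies below $s(u)$, so it agrees with $s(u)$ on $J$. Hence it equals $c^J(u)$.
\end{proof}

The next lemma depends on the finiteness of $\Gamma$.

\begin{lem}\label{finite}
\begin{enumerate}
\item For each $a\in\{0,1\}$ some function in $\G$ has a minterm with at least two entries equal to $a$.
\item If there is no test for $0$, then some polynomial coincides with $x\vee y$ on Boolean tuples.
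\end{enumerate}
\end{lem}

\begin{proof}
Let $r\ge2$ bound the arities in $\Gamma$, let $n>2^r+r^2+r$, and let $\alpha=(a,\dots,a)\in A^n$. In a definition of $N_\alpha(z,x)$ replace every subformula $\forall v\,\chi(v)$ by $\chi(z_0)\wedge\chi(z_1)\wedge\chi(z_2)$, where $z_2$ is a new variable. We get a formula $\exists y\,\Phi(z_0,z_1,z_2,x,y)$, where $\Phi$ is a conjunction of constraints of arity at most $r$. This formula holds whenever $x_i=z_{\bar a}$ for some $i$. Below we consider only solutions with $(z_0,z_1,z_2)=(0,1,\bot)$. None of them has $x=\alpha$. If a claim fails, we build one that does.

\emph{Claim 1.} For a nonempty $I\subseteq\{1,\dots,n\}$, the formula $\Phi$ is total with the inputs $z_0,z_1,z_2$ and $x_j$, $j\notin I$. Let $s^I$ be the least solution with $x_j=a$ for $j\notin I$. Suppose $s^{\{i\}}_w=d\ne\bot$. If the claim fails, a corresponding minterm involves at most one $x_k$. For all other $k$ we get $s^{\{i,k\}}_w=d$, and so $s^{\{k\}}_w=d$. Thus each variable has one value in all the solutions $s^{\{k\}}$ except at most one. Assign this value to it. On any $r$ variables this assignment agrees with some $s^{\{k\}}$. So it is a solution, and it has $x=\alpha$.

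\emph{Claim 2.} Take $a=0$. For a nonempty $K\subseteq\{1,\dots,n\}$, let $s^K$ now be the least solution in which $x$ is the characteristic tuple of $K$. Since $\Phi\wedge(x_i=z_1)$ is total, each $s^K_w$ is given by a polynomial on the sets $K$ containing a fixed $i$. As there is no test for $0$, changing an argument of a polynomial from $0$ to $1$ never turns a Boolean value into $\bot$. Let $D$ be the set of variables $w$ with $s^{\{j\}}_w\ne\bot$ for all $j$. Then $s^K_w\neq\bot$ for all $w\in D$ and all $K$.

The Boolean functions that are restrictions of polynomials form a clone with both constants. If it does not contain $\vee$, then by Post's classification \cite{Post} all its members are affine, or all are conjunctions and constants. In both cases we define $s^\varnothing_w$ for $w\in D$ with the following property. For any $r$ variables from $D$ and any $r$ indices $j$ there is $K\ne\varnothing$ such that on these variables
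\begin{equation}\label{generic}
s^K=s^\varnothing\quad\text{and}\quad s^{K\cup\{j\}}=s^{\{j\}}\ \text{ for each of the indices }j.
\end{equation}

In the affine case $e_k=s_w^{\{i,k\}}+s_w^{\{i\}}$ does not depend on $i\ne k$, since for two indices $i,j$ both sums equal $s_w^{\{i,j,k\}}+s_w^{\{i,j\}}$. It follows that $s^\varnothing_w:=s^{\{i\}}_w+e_i$ does not depend on $i$, and that $s^K_w=s_w^\varnothing+\sum_{k\in K}e_k$. Let $K$ consist of two indices, different from the given ones, that have equal coefficients for each of the $r$ variables.

In the case of conjunctions we cannot have $s_w^{\{i\}}=s_w^{\{j\}}=1$ and $s_w^{\{k\}}=0$, since the sets between $\{k\}$ and $\{i,j,k\}$ would give a disjunction. So $s_w^{\{k\}}$ has one value $s^\varnothing_w$ for all $k$ except at most one. For each $j$ we also have $s_w^{\{j,k\}}=s_w^{\{j\}}$ for all $k$ except at most one. Take $K=\{k\}$ avoiding the at most $r+r^2$ exceptions.

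Assign $s^\varnothing$ on $D$ and $\bot$ elsewhere. This gives $x=\alpha$. Consider a constraint $C$ with the set of variables $S$, and put $J=S\cap D$. For each $w\in S\setminus J$ choose $j$ with $s_w^{\{j\}}=\bot$. Take $K$ satisfying \eqref{generic} on $J$ for these indices. Apply Lemma~\ref{closure} to $\Phi\wedge(x_i=z_1)$ with $i\in K$, and write $c^{K'}$ for the assignment corresponding to $s^{K'}$. By \eqref{generic}, $c^{K\cup\{j\}}\sqsubseteq s^{\{j\}}$ on $S$. So $c_w^{K\cup\{j\}}=\bot$, and therefore $c_w^K=\bot$. Thus our assignment equals $c^K$ on $S$ and satisfies $C$.
\end{proof}

For $a,d\in\{0,1\}$, a \emph{gate from $a$ to $d$} is a function $\gamma\in\G$ such that
$$\gamma(a,a,\bar a)=d,\qquad\gamma(a,\bot,\bar a)=\gamma(\bot,a,\bar a)=\bot.$$
Thus $\gamma(x,y,\bar a)$ is a conjunction with arguments in $\{\bot,a\}$ and values in $\{\bot,d\}$. For each $a$ there is a gate from $a$. To get it, take the minterm from Lemma~\ref{finite}. Put the first variable at one position of $a$, the second at the other positions of $a$, the third at the positions of $\bar a$, and $\bot$ elsewhere.

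\section{Alternation of Quantifiers}

The encoding of quantifiers in the next proof is close to the one for quantified Horn-like formulas in \cite{KKF}, and to a trick of Ol\v{s}\'ak presented in \cite{ZM}.

\begin{lem}\label{pspace}
Suppose \textup{(S)} fails. Then $\QCSP(\Gamma)$ is PSpace-hard.
\end{lem}

\begin{proof}
Let $\Psi$ violate (S) at an input $u$, and let $y^*$ be the least tuple satisfying $\forall t\,\Psi(u,t,\dots,t,y)$. Then $\Psi(u,v,y^*)$ fails for some $v\in A^k$. The relation
$$\Psi(x,v,y)\wedge\forall t\,\Psi(x,t,\dots,t,y)$$
is total with the inputs $x,v$, and for each fixed $x$ its fibers have a common element. Its least function $g$ satisfies $g(u,v)\sqsupseteq y^*$. Equality holds for constant $v$ and fails for some $v$, which can be taken Boolean by monotonicity. Project onto an output coordinate where it fails. Substitute $u[z]$ for $x$, and substitute $t_0,t_1$ at the zeros and ones of this $v$. We get a total relation $E(z,t_0,t_1,y)$ whose fibers have a common element $b(z)$ for each fixed $z$. The polynomial $p(t_0,t_1)=g_E(z^*,t_0,t_1)$ satisfies
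$$p(0,0)=p(1,1)=\bot,\qquad p(0,1)\ne\bot.$$
By the symmetry between $0$ and $1$ we may assume that $p(0,1)=1$.

Now $p(t,1)$ and $p(0,t)$ are tests for $0$ and $1$, both with the value $1$. A gate from $1$, followed by $p(t,1)$ if it leads to $0$, gives a conjunction on $\{\bot,1\}$. So for each Boolean tuple $c$ of length at most $3$ there is $h_c\in\G$ such that $h_c(z^*,w)$ equals $1$ for $w=c$ and $\bot$ otherwise. Denote the relation $E(z,z_0,h_c(z,w),y)$ by $[w=c\Rightarrow y]$. It always allows $y=b(z)$, and $b(z^*)=1$. For $z=z^*$ it forces $y=1$ if $w=c$, and allows both $y=\bot$ and $y=1$ if $w\ne c$.

Let $Q_1x_1\dots Q_nx_n\,\varphi$ be a Boolean sentence with $\varphi$ in 3-DNF. Take the prefix
$$\forall z\ \exists q_0\ \exists q_1^0\exists q_1^1\forall x_1\exists q_1\ \dots\ \exists q_n^0\exists q_n^1\forall x_n\exists q_n$$
and the following constraints, where $e$ ranges over $\{0,1\}$:
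\begin{itemize}
\item $[w=c\Rightarrow q_n]$ for every term $w=c$ of $\varphi$;
\item $[(q_i,x_i)=(1,e)\Rightarrow q_i^e]$ for every $i$;
\item $[q_i^e=1\Rightarrow q_{i-1}]$ if $Q_i=\exists$;
\item $[(q_i^0,q_i^1)=(1,1)\Rightarrow q_{i-1}]$ if $Q_i=\forall$.
\end{itemize}
This sentence is true, since all existential variables can be set to $b(z)$.

Let $z=z^*$. By downward induction on $i$, a winning strategy must set $q_i=1$ whenever $x_1,\dots,x_i$ are Boolean and $Q_{i+1}x_{i+1}\dots Q_nx_n\,\varphi$ holds. Indeed, $q_i^e$ is chosen before $x_i$, so it must be $1$ if the move $x_i=e$ would force $q_i=1$. Conversely, the existential player wins by setting $q_i=1$ exactly when that formula holds, setting $q_i^e=1$ exactly when it holds for $x_i=e$, and playing $\bot$ otherwise. Here she treats universal moves $\bot$ as $0$. So she can avoid the pattern $q_0=1$ if and only if the Boolean sentence is false. It remains to apply Lemma~\ref{forbid}.
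\end{proof}

\begin{lem}\label{pitwo}
Suppose \textup{(S)} holds. Then every instance of $\QCSP(\Gamma)$ can be transformed in polynomial time into an equivalent instance $\forall x\exists y\,\Phi'$, where $x$ and $y$ are tuples of variables. Moreover, $\QCSP(\Gamma)$ is in coNP.
\end{lem}

\begin{proof}
Consider an instance $\forall x_1\exists y_1\dots\forall x_n\exists y_n\,\Phi$. Let $\Phi_i(v)$ be obtained from $\exists y_{i+1}\dots\exists y_n\,\Phi$ by substituting $v$ for all of $x_{i+1},\dots,x_n$. Put $V_i=\forall v\,\Phi_i(v)$, so that $V_n$ is equivalent to $\Phi$. For $i<n$ put
$$W_i=\forall x_{i+1}\exists y_{i+1}V_{i+1},\qquad
\Psi_i(x_{i+1},v_0,v_1,v_2)=\exists y_{i+1}\bigwedge_{j=0}^2\Phi_{i+1}(v_j).$$
Quantifying the four displayed variables of $\Psi_i$ universally gives $W_i$. Identifying them first and then quantifying gives $V_i$.

We claim that the instance is equivalent to
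\begin{equation}\label{relaxed}
\forall x_1\dots\forall x_n\exists y_1\dots\exists y_n\ (W_0\wedge\dots\wedge W_{n-1}).
\end{equation}
The plays of a winning strategy satisfy all $W_i$, which gives one direction. Suppose \eqref{relaxed} holds. Then each $W_0\wedge\dots\wedge W_i$ is total with the inputs $x_1,\dots,x_i$. The existential player keeps $(y_1,\dots,y_i)$ equal to the least element of its fiber. Given $x_{i+1}$, the formula $W_i$ says that this tuple extends to a solution of $V_{i+1}$. Hence the least solution of $W_0\wedge\dots\wedge W_i\wedge V_{i+1}$ extends it, and she plays the last entry of this solution. If $i+1<n$, then by (S) it is also the least solution of $W_0\wedge\dots\wedge W_{i+1}$. If $i+1=n$, she wins.

To remove the inner universal quantifiers from \eqref{relaxed}, add three universal variables in front. Replace each $W_i$ by the conjunction of the $3^4$ formulas obtained by substituting these variables for the four variables of $\Psi_i$. The prenex form is the required instance. If it is false, this is certified by a tuple $u$ on which the algorithm of Lemma~\ref{compute} reports falsity.
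\end{proof}

\section{The Tractable Case}

\begin{lem}\label{algorithm}
Suppose \textup{(T$_0$)} or \textup{(U$_0$)} holds. Then sentences $\forall x\exists y\,\Phi$ over $\Gamma$ can be evaluated in polynomial time.
\end{lem}

\begin{proof}
Condition (U$_0$) also implies \eqref{join}. Indeed, in both implications a minterm of $g$ below $u$ is also below $u\vee v$.

We may assume that every variable occurs in a constraint. Let $X$ be the set of universal variables. For $Y\subseteq X$, let $s^Y$ be the least solution that equals $0$ on $Y$ and $1$ on $X\setminus Y$. We compute it by Lemma~\ref{compute}, and reject at once if that algorithm reports falsity.

\emph{The algorithm.} For some variables $w$ we keep a set $Z_w\subseteq X$. Initially $Z_w=\{w\}$ for $w\in X$, and the other sets are undefined. For a constraint $C$, let $\mathcal B_C$ be the Boolean algebra of subsets of $X$ generated by the defined sets $Z_w$ with $w$ occurring in $C$. Call a set \emph{listed} if it belongs to some $\mathcal B_C$. Each $\mathcal B_C$ has bounded size.

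We compute $s^Y$ for all listed $Y$. Whenever $s^Y_w=0$, we replace $Z_w$ by $Z_w\cap Y$, or by $Y$ if it was undefined. We repeat this with the new listed sets until nothing changes. Every change defines or shrinks a set, so the time is polynomial. Finally, we accept if
\begin{enumerate}
\item[(a)] $s_w^{Z_w}=0$ whenever $Z_w$ is defined;
\item[(b)] $s^Y_w\ne1$ whenever $Y$ is listed and $Z_w\subseteq Y$;
\item[(c)] the algorithm of Lemma~\ref{compute} finds a solution with $x=(\bot,\dots,\bot)$.
\end{enumerate}
If the sentence is true, then the first implication in \eqref{join} gives (a), and the second one then gives (b). So we accept.

\emph{Correctness.} Suppose we accept. For $Y\subseteq X$ put $\val^Y_w=0$ if $Z_w$ is defined and contained in $Y$, and $\val^Y_w=1$ otherwise. Then $s^Y\sqsubseteq\val^Y$ for all listed $Y$. Fix any $U\subseteq X$. By (c) and Lemma~\ref{boolean}, it suffices to find a solution equal to $0$ on $U$ and $1$ on $X\setminus U$.

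In the case (T$_0$) call every listed $Y\subseteq U$ \emph{admissible} for every variable $w$. In the case (U$_0$) we additionally require $\val^Y_w=\val^U_w$. Let $D$ be the set of variables $w$ such that $s^Y_w\ne\bot$ for all $Y$ admissible for $w$. Clearly $X\subseteq D$. We show that the assignment equal to $\val^U$ on $D$ and to $\bot$ elsewhere is a solution.

Take a constraint $C$ with the set of variables $S$, and put $J=S\cap D$. For each atom of $\mathcal B_C$ introduce a new variable, and add to $\Phi$ the equalities between it and the members of the atom. By (c) and Lemma~\ref{boolean}, the result is total with the new variables as inputs. Let $s$ and $c$ be the functions from Lemma~\ref{closure} for this formula. For $Y\in\mathcal B_C$ let $[Y]$ be the Boolean input whose zeros are the atoms contained in $Y$. Thus $s([Y])=s^Y$ on the old variables. For any $Y\subseteq X$ put
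$$Y^\circ=\bigcup\{Z_w\mid w\in S,\ Z_w\subseteq Y\}.$$
Then $Y^\circ\in\mathcal B_C$, $Y^\circ\subseteq Y$, and $\val^{Y^\circ}=\val^Y$ on $S$.

The set $U^\circ$ is admissible for all variables of $S$. So the assignment $c([U^\circ])$, which satisfies $C$, equals $\val^U$ on $J$. It remains to show that it equals $\bot$ on $S\setminus J$. Assume that $w\in S\setminus J$ and $c_w([U^\circ])=d\ne\bot$. Then $d=s_w^{U^\circ}=\val^U_w$. Take any $Y$ admissible for $w$, and note that $Y^\circ\subseteq U^\circ$. We prove that $s^Y_w\ne\bot$, which contradicts $w\notin D$.

In the case (T$_0$) we have $c_w([Y^\circ])\ne\bot$, because there is no test for $0$. Both $s^Y$ and $s^{Y^\circ}$ equal $\val^Y$ on $J$. Hence $s^Y\sqsupseteq c([Y^\circ])$ on $S$, and $s^Y_w\ne\bot$.

In the case (U$_0$) take a $d$-minterm $m\sqsubseteq[U^\circ]$ of $c_w$. If $d=1$, it has no zeros. If $d=0$, then $Z_w\subseteq Y^\circ$ by admissibility. Also $s_w([Z_w])=0$ by (a), so (U$_0$) and Lemma~\ref{closure} give $Z(m)\subseteq Z([Z_w])$. In both cases $m\sqsubseteq[Y^\circ]$. Suppose $w'\in J$ and $s_{w'}(m)\ne\bot$. By monotonicity this value equals both $\val^U_{w'}$ and $\val^Y_{w'}$. So $Y$ is admissible for $w'$, and $s^Y_{w'}=s_{w'}(m)$. Thus $s^Y\sqsupseteq s(m)$ on $J$. Hence $s^Y\sqsupseteq c(m)$ on $S$, and $s^Y_w=d$.
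\end{proof}

\section{The coNP-Hard Case}

Fix a finite set of polynomials and consider the following \emph{circuit problem}. Given circuits $h_1,h_2$ built from them and $d_1,d_2\in\{0,1\}$, decide whether $h_1(u)=d_1$ and $h_2(u)=d_2$ for some Boolean $u$. The complement of this problem reduces to $\QCSP(\Gamma)$. Indeed, quantify $z$ and the inputs universally. Then add an existential variable and a total relation for each node of the circuits. This sentence is true, and its least solutions at $z^*$ evaluate the circuits. Now use Lemma~\ref{forbid} to forbid the pattern $(d_1,d_2)$ on the two outputs. By monotonicity, if the circuits take these values on some input, they do so on a Boolean one.

Recall that \emph{monotone 3-SAT}, in which every clause has only positive or only negative literals, is NP-complete \cite{GJ}.

\begin{lem}\label{notest}
Suppose there is no test for $0$ and \textup{(T$_0$)} fails. Then $\QCSP(\Gamma)$ is coNP-hard.
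\end{lem}

\begin{proof}
By Lemma~\ref{finite} we have a polynomial $\vee$ extending the disjunction. By monotonicity it equals $0$ only at $(0,0)$. If some polynomial extends the negation, we can encode satisfiability of Boolean circuits. Suppose none does. Since there is no test for $0$, the second implication in \eqref{join} holds. So the first one fails, and this gives a polynomial $p$ with
$$p(0,1)=p(1,0)=0,\qquad p(1,1)=1,\qquad p(0,0)\in\{0,\bot\}.$$

If $p(0,0)=0$, then $p$ extends the conjunction. We encode monotone 3-SAT, letting $h_1=1$ express the positive clauses and $h_2=0$ the negative ones. If $p(0,0)=\bot$, then on Boolean tuples $p(x_i\vee x_j,x_k)=0$ means $x_k=\neg(x_i\vee x_j)$. Combining such terms with $\vee$, we express any system of these equations by $h_1=0$. Taking a variable for $h_2$, we again encode satisfiability of Boolean circuits.
\end{proof}

A \emph{clause polynomial for $a\in\{0,1\}$} is a ternary polynomial that equals $\bot$ at $(\bar a,\bar a,\bar a)$ and takes one value $d\ne\bot$ at all other Boolean triples.

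\begin{lem}\label{clauses}
Suppose there are clause polynomials for $0$ and for $1$. Then $\QCSP(\Gamma)$ is coNP-hard.
\end{lem}

\begin{proof}
We encode monotone 3-SAT. Evaluate the positive clauses by the clause polynomial for $1$, repeating clauses so that their number is a power of $2$. Combine the results by a complete binary tree of gates. If the values on one level lie in $\{\bot,d\}$, then on the next level we use a gate from $d$. This gives $h_1$. The negative clauses give $h_2$ in the same way.
\end{proof}

To get a clause polynomial we want to give several relations a common output. The difficulty is that the result must be total for all values of $z$, and not only for $z^*$. This leads to the following definitions.

For $a,d\in\{0,1\}$, a function $\sigma(z,t)\in\G$ is a \emph{wire from $a$ to $d$} if $\sigma(z^*,\bot)=\bot$ and $\sigma(z^*,a)=d$. We write $a\to d$ if such a wire exists. Equivalently, some $d$-minterm of a function in $\G$ contains $a$. A test for $a$ with the value $d$ has the form $\ell(z^*,t)$ for a wire $\ell$ from $a$ to $d$, and we also call $\ell$ a test.

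A wire $\sigma$ is \emph{centered on $F\subseteq A^2$} if $\sigma=g_R$ for a total relation $R$ such that, for each $z'\in F$, the three fibers $R(z',t)$, $t\in A$, have a common element. It is \emph{centered} if it is centered on $A^2$. We note two facts.
\begin{itemize}
\item[(W1)] If $\sigma$ is a wire to $d$ centered on $F$, and $\tau$ is a wire from $d$ centered on $F'$, then $\tau(z,\sigma(z,t))$ is a wire centered on $F\cup F'$. It is a test if $\sigma$ is a test. To see this, compose the two relations.
\item[(W2)] If there are a test for $a$ with the value $d$ and a centered wire from $d$, then there is a clause polynomial for $a$. Indeed, (W1) gives a centered test with a relation $R$, and we take the total relation $\bigwedge_{i=1}^3R(z,x_i,y)$.
\end{itemize}

\begin{lem}\label{erase}
Suppose there is no centered wire from $a$. Let $R(v,t,y)$ be total with one output $y$, let $b\in\{0,1\}$, and let $u'$ be obtained from a tuple $u$ by erasing all entries equal to $a$. If $R(u',\bot)\cap R(u',b)\ne\varnothing$, then $R(u,\bot)\cap R(u,b)\ne\varnothing$.
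\end{lem}

\begin{proof}
Consider $E(z,v,t)=\exists y\,(R(v,t,y)\wedge R(v,z_b,y))$ with the output $t$. Every fiber contains $z_b$. If the claim fails, then $g_E(z^*,u')=\bot$ and $g_E(z^*,u)\ne\bot$. Restore the erased entries one at a time, and let $u''$ be the last tuple on which the value is $\bot$. Substitute $u''[z]$ for $v$, leaving a variable at the position that is restored next. This gives a centered wire from $a$, a contradiction.
\end{proof}

\begin{lem}\label{meet}
Suppose $R$ is total with one output, $g_R(v)=d\ne\bot$, and $d\in R(v')$. Then $d\in R(v\sqcap v')$.
\end{lem}

\begin{proof}
Consider $R(v[z],y)\wedge R(x,y)$ together with the equalities $x_i=z_{v_i}$ for all $i$ such that $v_i=v_i'\ne\bot$. This relation is total with the inputs $z$, as we can take $x=v[z]$. All tuples in its fiber at $z^*$ have $y=d$, and the fiber contains $(v,d)$ and $(v',d)$. So its least element is $(v\sqcap v',d)$.
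\end{proof}

\begin{lem}\label{twoway}
Suppose there are tests for $0$ and for $1$, $0\to1$, and $1\to0$. Then there are clause polynomials for $0$ and for $1$.
\end{lem}

\begin{proof}
Assume the contrary. Using wires we can give both tests either value. So by (W2) there are no centered wires. There is also no polynomial $p$ with $p(\bot,\bot)=\bot$, $p(b,\bot)\ne\bot$, and $p(\bot,b)\ne\bot$ for some $b\in\{0,1\}$. Such a polynomial followed by a wire to $b$ would be a disjunction on $\{\bot,b\}$, and would give both clause polynomials.

First, for every $z'\in A^2$ we find a wire $\sigma$ such that $\sigma(z',t)=\bot$ for some Boolean $t$. By monotonicity we may assume that $z'$ is Boolean. Let $\ell$ be a test for $1$, so that $\ell(0,1,0)=\bot$.
\begin{itemize}
\item For $z'=(0,1)$ take $\ell$.
\item For $z'=(1,1)$ take $\ell$ if $\ell(1,1,1)=\bot$, and $\ell(t,z_1,t)$ otherwise. The case $z'=(0,0)$ is symmetric.
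\item For $z'=(1,0)$ take $\ell$ if $\ell(1,0,1)=\bot$. Otherwise put $k(z)=\ell(z_1,z_0,z_1)$. Then $k(z^*)=d\ne\bot$ and $k(z')=\bot$. Substitute $k(z)$ for $z_d$ in the wire found for $(d,d)$. This keeps $z^*$ and turns $z'$ into a pair below $(d,d)$.
\end{itemize}

Thus the values $\sigma(z',t)$, $t\in A$, lie in $\{\bot,b\}$ for some Boolean $b$. Suppose $\sigma$ is a wire to $a$, and let $\gamma=g_R$ be a gate from $a$. By the first paragraph, $\gamma(b,\bot,\bot)=\bot$ or $\gamma(\bot,b,\bot)=\bot$. By symmetry assume the latter. Then $R(\bot,\bot,\bot)$ and $R(\bot,b,\bot)$ both contain $\bot$. Applying Lemma~\ref{erase} twice, we get
$$R(z'_a,\bot,z'_{\bar a})\cap R(z'_a,b,z'_{\bar a})\ne\varnothing.$$
So the wire $\gamma(z_a,\sigma(z,t),z_{\bar a})$ is centered on $\{z'\}$. Compose these wires for all $z'$, inserting wires between $0$ and $1$ where needed. By (W1) we get a centered wire, a contradiction.
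\end{proof}

\begin{lem}\label{oneway}
Suppose there is a test for $0$, $0\not\to1$, and \textup{(U$_0$)} fails. Then there is a clause polynomial for $0$. If there is a test for $1$ with the value $0$, then there is also a clause polynomial for $1$.
\end{lem}

\begin{proof}
Since $0\not\to1$, a function from $\G$ that takes the value $1$ keeps it when zeros in its argument are erased. All wires and gates from $0$ lead to $0$. In this proof ``wire'' means a wire from $0$. Let $\ell$ be a test for $0$, and let $\gamma=g_Q$ be a gate from $0$. Thus
$$\ell(0,1,0)=\gamma(0,0,1)=0,\qquad\ell(0,1,1)=\gamma(0,\bot,1)=\gamma(\bot,0,1)=\bot.$$
By (W2) we may assume that no wire is centered. Let $F$ be the set of all $z'$ such that no wire is centered on $\{z'\}$. By (W1) some wire is centered on $A^2\setminus F$; let $C$ be its relation. In particular, $F\ne\varnothing$.

\emph{Step 1. If $k\in\G$, $k(z^*)=0$, and $z'\in F$, then $k(z')=1$.}
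Assume that $k(z')\ne1$. Then $\ell(k(z'),z_1',t)\ne1$ for all $t$, since otherwise erasing zeros and monotonicity would give $\ell(0,1,1)=1$. For $e\in\{\bot,1\}$ the fibers $Q(\bot,\bot,e)$ and $Q(\bot,0,e)$ contain $\bot$. By Lemma~\ref{erase}, the fibers $Q(k(z'),\bot,z_1')$ and $Q(k(z'),0,z_1')$ intersect. So the wire $\gamma(k(z),\ell(k(z),z_1,t),z_1)$ is centered on $\{z'\}$, a contradiction.

It follows that $z_0'=1$ for all $z'\in F$, and that $k(0,1)=0$ implies $k(1,1)=1$. Moreover, for every wire $\sigma$ and every $z'\in F$ we have
\begin{equation}\label{identity}
\sigma(z',1)=1,\qquad\sigma(z',\bot)=\bot,\qquad\sigma(z',0)\ne1.
\end{equation}
The first equality is Step 1 for $\sigma(z,z_0)$. If the second failed, $\sigma(z',t)$ would be constant, and $\sigma$ would be centered on $\{z'\}$. The third claim follows from the second by erasing the zero.

\emph{Step 2. There is a test $\mu$ for $0$ such that $\mu(z',1)=1$ and $\mu(z',0)=\mu(z',\bot)=\bot$ for all $z'\in F$.}
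By \eqref{identity} it suffices to find, for each $z'\in F$, a wire $\sigma$ with $\sigma(z',0)=\bot$, and to apply all these wires after $\ell$. For $z'=(1,1)$ and $z'=(1,\bot)$ take $\gamma(t,\ell(t,z_1,z_0),z_1)$. For $z'=(1,0)$ take $\ell$. Indeed, if $\ell(1,0,0)=0$, then $k(z)=\ell(z_1,z_0,z_0)$ has $k(z^*)=0$ and $k(z')=\bot$, contrary to Step 1.

\emph{Step 3. There is $k\in\G$ with $k(0,1)=0$ and $k(1,\bot)\ne1$.}
Assume the contrary. For a tuple $u$ let $u^+$ have $1$ on $Z(u)$ and $\bot$ elsewhere. Considering $k(z)=g(u[z])$, we see that $g(u)=0$ implies $g(u^+)=1$ for all $g\in\G$.

Since (U$_0$) fails, there are a total relation $R$, a section $g\in\G$, a tuple $u$ with $g(u)=0$, and a $0$-minterm $m$ of $g_R$ such that $T=Z(m)\setminus Z(u)$ is nonempty. Let $m(p,e,t)$ be obtained from $m$ by putting $p$ on $Z(m)\setminus T$, $e$ at the ones of $m$, and $t$ on $T$.

Let $e\in\{\bot,1\}$. The tuple $v=m(1,e,1)$ lies above $m^+$, so $g_R(v)=1$. Let $v'$ be $u^+$ if $e=\bot$, and $u^+$ with $1$ written at the ones of $m$ if $e=1$. Then $g(v')=1$, so $1\in R(v')$. We have $v\sqcap v'=m(1,e,\bot)$, and Lemma~\ref{meet} gives
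$$R(m(1,e,\bot))\cap R(m(1,e,1))\ne\varnothing.$$
By Lemma~\ref{erase} this also holds for $e=0$. Hence, by Step 2, the wire $g_R(m(z_0,z_1,\mu(z,t)))$ is centered on $F$. This is a contradiction.

\emph{Step 4. The clause polynomials.}
Take $k$ from Step 3, and put $\lambda_0=\mu$ and $\lambda_1(z,t)=\mu(z,k(z_0,t))$. We have $k(1,t)=1$ exactly when $t=1$. Therefore
\begin{itemize}
\item $\lambda_0(z',t)=\lambda_1(z',t)$ for all $z'\in F$ and $t\in A$;
\item at $z^*$ both functions take values in $\{\bot,0\}$, and $\lambda_0(z^*,0)=\lambda_1(z^*,1)=0$.
\end{itemize}
If there is a test $\ell'$ for $1$ with the value $0$, replace $\lambda_1$ by
$$\gamma(\lambda_1(z,t),\mu(z,\ell'(z,t)),z_1),$$
which is a test for $1$. Both properties are preserved. Indeed, let $z'\in F$. Step 1 gives $\ell'(z',z_1')=1$, and hence $\ell'(z',1)=1$. Applying \eqref{identity} to the wire $\gamma(t,z_0,z_1)$, we get $\gamma(1,1,z_1')=1$ and $\gamma(\bot,1,z_1')=\bot$.

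Let $a$ be the value for which we need a clause polynomial. Then $\lambda_a(z^*,\bar a)=\bot$. For $c\in\{0,1\}^3$ put
$$h_c(z,x)=\gamma\bigl(\gamma(\lambda_{c_1}(z,x_1),\lambda_{c_2}(z,x_2),z_1),\lambda_{c_3}(z,x_3),z_1\bigr),$$
and consider the relation
$$\bigwedge_{c\ne(\bar a,\bar a,\bar a)}C(z,h_c(z,x),y).$$
It is total: for $z\in F$ all $h_c$ coincide, and for $z\notin F$ the fibers of $C$ have a common element. Let $z=z^*$. For a Boolean $x\ne(\bar a,\bar a,\bar a)$ the conjunct with $c=x$ forces $y=0$. For $x=(\bar a,\bar a,\bar a)$ all $h_c$ in the conjunction equal $\bot$, so $y=\bot$ is allowed. Hence its least function gives a clause polynomial for $a$.
\end{proof}

\section{Proof of Theorem 1, Theorem 3, and Theorem 4}

\begin{proof}[Proof of Theorem~\ref{flat}]
The problem $\QCSP(\Gamma)$ is always in PSpace, so Lemmas~\ref{least} and~\ref{pspace} give the first case. Lemmas~\ref{pitwo} and~\ref{algorithm}, with the symmetry between $0$ and $1$, give the second.

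In the third case the problem is in coNP by Lemma~\ref{pitwo}. If a test for $0$ or for $1$ is missing, it is coNP-hard by Lemma~\ref{notest} or its symmetric version. Otherwise, by Lemma~\ref{clauses}, it suffices to find both clause polynomials. If $0\to1$ and $1\to0$, we use Lemma~\ref{twoway}. If not, we may assume that $0\not\to1$, and Lemma~\ref{oneway} gives a clause polynomial for $0$. If $1\to0$, there is a test for $1$ with the value $0$, and the same lemma gives a clause polynomial for $1$. If $1\not\to0$, the symmetric version of that lemma gives it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
Let $\Gamma=\{M,N\}$, where $N=A^2\setminus\{(0,1),(1,0)\}$ and
$$M(x_1,x_2,y)=(y=1\Leftrightarrow x_1=x_2=1)\wedge(x_1=x_2=0\Rightarrow y=0).$$
Let $f$ be a surjective polymorphism. Since $M$ contains the graph of $\sqcap$, the sets $f^{-1}(0)$ and $f^{-1}(1)$ are closed under $\sqcap$ and have least elements. Since $f$ preserves $N$, these elements have different Boolean entries at some position. So $\Gamma$ is flat.

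The operation $\sqcap$ preserves $\Gamma$, which gives (L). The following surjective operations also preserve $\Gamma$, as one checks directly. They equal $\bot$ in all cases not shown.
$$
\begin{array}{l|l|l}
&\text{equals $0$ if}&\text{equals $1$ if}\\\hline
f_1(x,w,w')&x=w=0&x=w'=1\\
f_2(x,w)&x=0\text{ and }w=1&x=1\\
f_3(x,w,w')&x=0\text{ and }(w=0\text{ or }w'\ne1)&x=1
\end{array}
$$
To check (S), let $y\sqsupseteq y^*$ be the two least elements at an input $u$. For any tuple $v$, applying $f_1$ to $(u,v,y)$, $(u,0,\dots,0,y^*)$, and $(u,1,\dots,1,y^*)$ gives $(u,v,y^*)\in\Psi$. Hence $y=y^*$.

To check (U$_0$), note that $g(f(u^1,\dots,u^k))\sqsubseteq f(g(u^1),\dots,g(u^k))$ for all $g\in\G$ and all surjective polymorphisms $f$. Let $u'$ be $u$ with its zeros erased. From $u=f_1(u,u,u')$ we see that $g(u)=1$ implies $g(u')=1$. Let $u^+$ have $1$ on $Z(u)$ and $\bot$ elsewhere. From $u=f_2(u,u^+)$ we see that $g(u)=0$ implies $g(u^+)=1$. Assume that $R,g,u,m$ violate (U$_0$), and let $m'$ be $m$ with one position of $Z(m)\setminus Z(u)$ erased. Applying $f_3$ to $(m,0),(m',\bot),(u^+,1)\in R$ gives $(m,\bot)\in R$, a contradiction. Thus $\QCSP(\Gamma)$ is in P.

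Now add the constants. The language stays flat, and (L) and (S) still hold, because $\sqcap$ and $f_1$ are idempotent. The total relations
$$\bigwedge_{i=1}^3M(x_i,0,y)\qquad\text{and}\qquad\bigwedge_{i=1}^3\exists w\,(M(x_i,1,w)\wedge M(x_i,y,w))$$
give clause polynomials for $0$ and for $1$. By Lemmas~\ref{pitwo} and~\ref{clauses} the problem is coNP-complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \cite{Z15}, $\Pol(\Gamma)$ has the PGP or the EGP property. In the first case $\QCSP(\Gamma)$ is in P or NP-complete by \cite{Z21}. In the second case it is in P, coNP-complete, or PSpace-complete by Lemma~\ref{toflat} and Theorem~\ref{flat}.
\end{proof}

\end{document}
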